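# Local convergence of the boundary expansion of the Cheng–Yau metric

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the logarithmic boundary expansion of the Cheng–Yau Kähler–Einstein metric converges near every real analytic, strictly pseudoconvex boundary point. Convergence was known when the entire boundary is analytic. In the local case only tangential Gevrey-2 estimates were known, and convergence was expected to fail. The proof localizes the commuting vector field method of Derridj and Tartakoff. The same argument gives local analyticity for fully nonlinear, maximally subelliptic systems on contact manifolds.

## 1. Introduction

Let $n\ge2$, let $U\subset\mathbb C^n$ be open, and let $\rho$ be real analytic on $U$, with $d\rho\ne0$ on $\Gamma=\{\rho=0\}$. Assume that $U^+=\{\rho>0\}$ is strictly pseudoconvex along $\Gamma$. We study smooth solutions of

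$$\det(w_{j\bar k})=e^{(n+1)w},\quad (w_{j\bar k})>0\ \text{ in }U^+,\qquad w\to+\infty\ \text{ at each point of }\Gamma. \tag{1}$$

The main example is the potential of the complete Kähler–Einstein metric of a bounded pseudoconvex domain [CY, MY], near a point where the boundary is analytic and strictly pseudoconvex.

### Previous results

Fefferman [Fe] constructed approximate solutions of (1). On smooth bounded strictly pseudoconvex domains, Lee and Melrose [LM] proved that $w+\log\rho$ has an asymptotic expansion in powers of $\rho$ and $\rho^{n+1}\log\rho$. Graham [Gr] showed that the formal solutions depend on one free function on $\Gamma$. Bland [Bl] and Gontard [Go] proved local regularity of finite order.

The best results on convergence are due to Han and Jiang [HJ], for bounded strictly pseudoconvex domains:

* If the **entire** boundary is analytic, the expansion converges.
* If only a portion is analytic, tangential derivatives of order $k$ are bounded near that portion by $C^{k+1}(k!)^2$.

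They also give a model linear equation for which the exponent $2$ is sharp, and write that this "suggests that there is no local convergence theorem for the complex Monge-Ampère equation".

### New results

We show that the local convergence theorem is true, with no global hypothesis.

**Theorem A.** *Let $w$ solve (1) and let $p\in\Gamma$. There is a real analytic function $A$, defined near $(p,0)\in\mathbb C^n\times\mathbb R$, such that*

$$w(z)=-\log\rho(z)+A\big(z,\ \rho(z)^{n+1}\log\rho(z)\big)\qquad\text{for }z\in U^+\text{ near }p.$$

*More precisely, normalize $\rho$ and choose analytic coordinates $(y,\rho)$ as in §3. Then there is a convergent expansion*

$$w+\log\rho=\sum_{j\ge1}\ \sum_{0\le k\le j/(n+1)}u_{jk}(y)\,\rho^j(\log\rho)^k .$$

*The map $w\mapsto u_{n+1,0}$ is a bijection from germs at $p$ of solutions of (1) onto germs at $p$ of real analytic functions $\Gamma\to\mathbb R$. If the obstruction $u_{n+1,1}$ vanishes near $p$, then $e^{-w}$ extends analytically across $\Gamma$ near $p$.*

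The method also settles a question about nonlinear subelliptic equations. Local analytic hypoellipticity for linear equations on contact manifolds is due to Treves [Tr] and Tartakoff [Ta]; see also Métivier [Me]. Tartakoff and Zanghirati [TZ] asked for the quasilinear analogue and proved it for a model in the plane. For semilinear models see, for example, [HT]. Derridj and Tartakoff [DT] treated a class of quasilinear sums of squares globally, on compact manifolds.

For a word $I=(i_1,\dots,i_l)$, possibly empty, write $X_I=X_{i_1}\cdots X_{i_l}$ and $|I|=l$.

**Theorem B.** *Let $X_1,\dots,X_{2d}$ be an analytic frame of a contact distribution on an open subset of $\mathbb R^{2d+1}$. Let $u$ be a smooth vector-valued solution of a real analytic system $F(y,(X_Iu)_{|I|\le\mu})=0$, with $\mu\ge1$. Suppose that each point has a neighborhood on which the linearization $L$ at $u$ satisfies*

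$$\sum_{|I|\le\mu}\|X_Ih\|_{L^2}\le C\big(\|Lh\|_{L^2}+\|h\|_{L^2}\big),\qquad h\in C_c^\infty. \tag{2}$$

*Then $u$ is real analytic. Condition (2) holds for square systems with $\mu=2$ whenever, along $u$,*

$$\sum_{j,k,\alpha,\beta}\frac{\partial F^\alpha}{\partial(X_jX_ku^\beta)}\,\xi_j^\alpha\xi_k^\beta>0\qquad\text{for all real }\xi\ne0. \tag{3}$$

This gives the Heisenberg group version of Hilbert's nineteenth problem. If $f$ is analytic and $0<\lambda I\le D^2f\le\Lambda I$, then scalar local minimizers of $\int f(X_1u,\dots,X_{2d}u)$ are smooth by [Ca, Xu], and hence analytic by Theorem B.

### Method

The idea of [DT] is to differentiate the equation along a global analytic vector field that is transverse to the contact distribution and preserves it. The commutators then stay horizontal. A maximal estimate in a Banach algebra controls the nonlinear terms, and compactness of the manifold removes the need for cutoffs.

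We observe that a ball can replace the compact manifold. There are polynomial contact vector fields that vanish to any prescribed order on its boundary and span the tangent space at its center. This uses the contact condition. If the $X_j$ were coordinate fields, a field preserving their span would have a transverse component constant along the leaves, and that component could not be localized.

We organize the derivatives through flows, as in Angenent's parameter trick [An]. Flows with polynomial cutoffs were used for the thin obstacle problem in [KRS]. The field $V_f$ below is the first-order case of Tartakoff's localization of $T$ [Ta]. Section 5 is a self-contained Fuchsian argument in the tradition of [KL, GT].

Apart from classical facts, the only outside result needed for Theorems A and B is the following.

**Savin's theorem [Sa].** *Let $F(\nabla^2v,\nabla v,v,x)$ be nondecreasing in $\nabla^2v$, with $F(0,0,0,x)=0$. Suppose that, in a fixed neighborhood of the zero jet, $F$ is uniformly elliptic and bounded in $C^2$. Let $0<\alpha<1$. There are $\delta,C>0$, depending only on these data, such that each solution of $F=0$ on $B_1$ with $|v|\le\delta$ satisfies $\|v\|_{C^{2,\alpha}(B_{1/2})}\le C$.*

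## 2. Two lemmas

Put $\nu=2d+1$. By the analytic Darboux theorem, every analytic contact distribution is locally the span $\mathcal H$ of

$$X_j=\partial_j,\qquad X_{d+j}=\partial_{d+j}+y_j\partial_\nu\qquad(1\le j\le d)$$

on $\mathbb R^\nu$. With $T=\partial_\nu$, the only nonzero brackets are $[X_j,X_{d+j}]=T$. These fields are left invariant for the product $y\cdot y'=y+y'+(0,\dots,0,\sum_{j\le d}y_jy'_{d+j})$.

**Lemma 1.** *Let $B=\{|y|<R\}$ and $k\ge2$. There are diffeomorphisms $\Phi_a$ of $\mathbb R^\nu$, for $a\in\mathbb R^\nu$, jointly $C^k$ in $(a,y)$, such that:*

1. *$\Phi_0=\mathrm{id}$, and each $\Phi_a$ preserves $\mathcal H$ and is the identity outside $B$;*
2. *the map $(a,y)\mapsto\Phi_a(y)$, restricted to small $a$ and $y\in\bar B$, extends holomorphically to a complex neighborhood of $\{0\}\times\bar B$;*
3. *$a\mapsto\Phi_a(0)$ is an analytic local diffeomorphism at $0$.*

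*Proof.* For a function $f$ set

$$V_f=fT+\sum_{j=1}^d\big((X_{d+j}f)X_j-(X_jf)X_{d+j}\big).$$

The $T$ component of $[X_i,V_f]$ is $X_if-X_if=0$, so the flow of $V_f$ preserves $\mathcal H$.

Let $\psi=(R^2-|y|^2)^{k+2}$, and let $V_1,\dots,V_\nu$ be the fields associated with $y_1\psi,\dots,y_{2d}\psi,\psi$. They are polynomial and vanish to order $k+1$ on $\partial B$. Since $d\psi(0)=0$, they form a basis at $0$. Replace them by zero outside $B$, which gives $C^k$ fields, and set

$$\Phi_a=\exp(a_1V_1)\circ\dots\circ\exp(a_\nu V_\nu).$$

Properties 1 and 3 follow. The ball $\bar B$ is invariant, and on it these flows are the flows of polynomial fields. This gives property 2. ∎

The next lemma is an abstract form of the recursion in [DT]. It requires an a priori estimate, but no solvability.

**Lemma 2.** *Let $E,E'$ be complex Banach spaces, and let $G$ be a holomorphic map from a neighborhood of $(0,0)\in\mathbb C^\nu\times E$ to $E'$. Suppose that $L=\partial_hG(0,0)$ satisfies $\|h\|\le C\|Lh\|$. Suppose that $h_a\in E$ is given for small real $a$, with*

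$$G(a,h_a)=0,\qquad h_0=0,\qquad h_a\to0\ \text{ as }a\to0.$$

*Then, near $a=0$, $h_a$ is the sum of a convergent power series in $a$ with coefficients in $E$.*

*Proof.* Write $G(a,h)=Lh-N(a,h)$. For small arguments,

$$\|N(a,h)-N(a,h')\|\le C(|a|+\|h\|+\|h'\|)\,\|h-h'\|. \tag{4}$$

Hence small solutions of $G(a,\cdot)=0$ are unique, and $h_a=O(|a|)$.

We construct polynomials $P_k$ of degree at most $k$ with $h_a=P_k(a)+O(|a|^{k+1})$, starting with $P_0=0$. Given $P_{k-1}$, let $Q_k$ be the Taylor polynomial of degree $k$ of $N(a,P_{k-1}(a))$. By (4),

$$Lh_a=Q_k(a)+O(|a|^{k+1}).$$

The range $LE$ is closed. The image of $Q_k$ in $E'/LE$ is $O(|a|^{k+1})$ for real $a$, so it is zero. Thus $P_k=L^{-1}Q_k$ has the required property. The $P_k$ are the truncations of a single formal series $P$.

Put $\|\sum p_\gamma a^\gamma\|_\tau=\sum\|p_\gamma\|\tau^{|\gamma|}$. The $l$-linear Taylor coefficients of $N$ have norm at most $C^l$. Also $N(0,0)=0$, and the linear part of $N$ involves only $a$. Therefore

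$$\|P_k\|_\tau\le C_1\big(\tau+\|P_{k-1}\|_\tau^2\big)$$

whenever $\tau+\|P_{k-1}\|_\tau$ is below a fixed constant. For small $\tau$, induction gives $\|P_k\|_\tau\le2C_1\tau$ for all $k$. So $P$ converges.

The holomorphic function $G(a,P(a))$ vanishes to infinite order at $0$, hence identically. By uniqueness, $h_a=P(a)$ for small real $a$. ∎

## 3. The Monge–Ampère equation near the boundary

### 3.1 Normalization and barriers

The first assertion of Theorem A is unchanged if $\rho$ is multiplied by a positive analytic function. Fefferman's operator

$$J(\sigma)=(-1)^n\det\begin{pmatrix}\sigma&\sigma_{\bar k}\\ \sigma_j&\sigma_{j\bar k}\end{pmatrix}$$

satisfies $\det((-\log\sigma)_{j\bar k})=\sigma^{-n-1}J(\sigma)$ where $\sigma>0$. On $\Gamma$ we have $J(\rho)>0$ and $J(f\rho)=f^{n+1}J(\rho)$. Replace $\rho$ by $J(\rho)^{-1/(n+1)}\rho$, and then by $\rho-\lambda\rho^2$ with $\lambda$ large. Near $p$ we now have

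$$J(\rho)=1+O(\rho),\qquad(-\rho_{j\bar k})>0.$$

Set $u=w+\log\rho$.

**Lemma 3.** *Near $p$, $|u|\le C\rho$.*

*Proof.* We use the following comparison. Suppose that $v$ is plurisubharmonic with $\det(v_{j\bar k})\ge e^{(n+1)v}$, and that $\det(v'_{j\bar k})\le e^{(n+1)v'}$. Then $v-v'$ has no positive local maximum, since at such a point $0\le(v_{j\bar k})\le(v'_{j\bar k})$.

Fix a small ball $\mathcal B$ centered at $p$, and let $q\in\Gamma$ lie in the concentric ball of half the radius. All constants below are independent of $q$ and of the small parameter $\varepsilon>0$. By Taylor's formula, the pluriharmonic function

$$\phi_q(z)=\operatorname{Re}\Big(2\sum\rho_j(q)(z_j-q_j)+\sum\rho_{jk}(q)(z_j-q_j)(z_k-q_k)\Big)$$

satisfies $\phi_q\ge\rho+c|z-q|^2$ on $\bar{\mathcal B}$, with $c>0$.

*Lower bound.* Let $\sigma=\rho+\varepsilon+|z-q|^4$. On $\bar{\mathcal B}\cap U^+$, the function $-\log\sigma$ is plurisubharmonic, and

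$$|\log J(\sigma)|\le C(\rho+\varepsilon+|z-q|^2)\le C'(\phi_q+\varepsilon).$$

So $v=-\log\sigma-M(\phi_q+\varepsilon)$ is a subsolution for large $M$. On $\partial\mathcal B\cap U^+$, $w$ is bounded below, while $\sigma$ and $\phi_q$ have positive lower bounds. Hence $v\le w$ there for large $M$. Also $v-w\to-\infty$ at $\Gamma$. Thus $v\le w$ on $\mathcal B\cap U^+$.

*Upper bound.* Let $\sigma=\rho-\varepsilon-M_0|z-q|^4$, with $M_0$ so large that $\sigma<0$ on $\partial\mathcal B$. The set $\mathcal B\cap\{\sigma>0\}$ is relatively compact in $\mathcal B\cap U^+$, and on it $J(\sigma)\le1+C(\phi_q+\varepsilon)$. For large $M$, the function $v'=-\log\sigma+M(\phi_q+\varepsilon)$ is a supersolution on this set and tends to $+\infty$ at its boundary. Thus $w\le v'$ there.

Let $\varepsilon\to0$. Given $z$ near $p$, take for $q$ the nearest point of $\Gamma$. Then $|z-q|+\phi_q(z)\le C\rho(z)$, and the two bounds give the lemma. ∎

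### 3.2 An adapted frame

Take $d=n-1$. Choose analytic coordinates $(y,x)\in\mathbb R^\nu\times\mathbb R$ centered at $p$, with $x=\rho$, in which the complex tangent distribution of $\Gamma$ is $\mathcal H$. Put

$$r=\sqrt x,\qquad D=r\partial_r,\qquad Z=(D,\ rX_1,\dots,rX_{2d},\ r^2T).$$

Let $\mathcal V$ be the module spanned by the $Z_i$ over the complex-valued analytic functions of $(y,r)$ near $(0,0)$. It is closed under brackets.

Choose analytic $(1,0)$ fields $W_1,\dots,W_n$, orthonormal for $(-\rho_{j\bar k})$, with $W_j\rho=0$ for $j<n$ and $W_n\rho=b>0$. The fields

$$e_j=rW_j\quad(j<n),\qquad e_n=r^2(b^2+x)^{-1/2}W_n \tag{5}$$

are orthonormal for $(-\log\rho)_{j\bar k}=-\rho_{j\bar k}/\rho+\rho_j\rho_{\bar k}/\rho^2$.

For $j<n$, the field $W_j$ is a combination of the $X_i$ and $xT$. It follows that all $e_j,\bar e_j$ belong to $\mathcal V$. Modulo $r\mathcal V$, those with $j<n$ span the $rX_i$, and $e_n,\bar e_n$ span $D,r^2T$. So the $e_j,\bar e_j$ form a basis of $\mathcal V$. In particular, $\mathcal V$ is closed under taking $(0,1)$ parts.

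The complex Hessian in this frame is

$$H_{jk}(u)=\sum_{s,t}u_{s\bar t}\,e_j^s\,\overline{e_k^t}=e_j\bar e_ku-[e_j,\bar e_k]^{0,1}u.$$

It is therefore a combination of the $Z_Iu$, $1\le|I|\le2$, with coefficients analytic in $(y,r)$. Equation (1) becomes

$$\mathcal F\big(y,r,(Z_Iu)_{|I|\le2}\big):=\det\big(\delta_{jk}+H_{jk}(u)\big)-\frac{e^{(n+1)u}}{J(\rho)}=0. \tag{6}$$

Here $\mathcal F$ is holomorphic for $(y,r)$ near $0$ and all values of the jet variables, and $\mathcal F(y,r,0)=O(r^2)$.

For a function of $x$ alone,

$$\operatorname{tr}H(f(x))=-(n-1)xf'+\frac{x^2(b^2f''-f')}{b^2+x}.$$

So at $r=0$, the part of the linearization of (6) at $0$ that contains no $y$ derivatives is

$$(x\partial_x)^2-n\,x\partial_x-(n+1)=\tfrac14\,\mathcal I(D),\qquad \mathcal I(D)=(D+2)(D-m),\quad m=2n+2.$$

Write $\mathbf ju=(r^{|\beta|}\partial_y^\beta D^iu)_{i+|\beta|\le2}$, and call the corresponding variables $\zeta_{i\beta}$. Each $Z_Iu$ with $|I|\le2$ is a combination of these entries with polynomial coefficients. Thus (6) can also be written as

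$$\mathcal I(D)u=N(y,r,\mathbf ju),\qquad N(y,r,\zeta)=\sum_{\beta\ne0}c_{i\beta}(y)\zeta_{i\beta}+O(|r|+|\zeta|^2). \tag{7}$$

Here $N(y,r,\mathbf ju)=\mathcal I(D)u-4\mathcal F$, and $N$ is holomorphic for $(y,r)$ near $0$ and all $\zeta$.

### 3.3 A Hölder estimate

Give $S=\mathbb R^\nu\times(0,\infty)$ the Riemannian metric for which $Z$ is orthonormal. Fix $\alpha\in(0,1)$. For $K\subset S$, let $C^\alpha(K)$ be the Banach algebra of bounded functions that are $\alpha$-Hölder for the distance of $S$. We take

$$K=\bar B\times(0,R],\qquad B=\{|y|<R\}.$$

Functions that are $C^1$ on $\bar B\times[0,R]$ belong to $C^\alpha(K)$.

Let $\delta_sy=(sy_1,\dots,sy_{2d},s^2y_\nu)$. For $P=(y_0,r_0)$, the map $\lambda_P(y,r)=(y_0\cdot\delta_{r_0}y,\ r_0r)$ preserves every $Z_i$ and sends $(0,1)$ to $P$. These maps give uniform charts on $S$, in which we apply interior estimates.

**Lemma 4.** *For small $R$, we have $r^{-2}Z_Iu\in C^\alpha(K)$ for $|I|\le2$.*

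*Proof.* Let $P$ be near $(0,0)$, put $\kappa=r_0^2$, and consider $v=u\circ\lambda_P$ on a fixed small ball about $(0,1)$. Write (6) there as $F_P(\nabla^2v,\nabla v,v,\cdot)=0$, replacing the determinant by $0$ outside the cone of nonnegative Hermitian matrices.

Then $F_P$ is nondecreasing in $\nabla^2v$. By §3.2, near the zero jet it is uniformly elliptic and has bounded derivatives of each order, uniformly in $P$. Put $f=F_P(0,0,0,\cdot)$. By Lemma 3,

$$\|v\|_{L^\infty}+\|f\|_{C^2}\le C\kappa.$$

To remove the inhomogeneous term, add a variable $s$. The function $\tilde v=v+\kappa s$ solves

$$F_P(\nabla^2\tilde v,\nabla\tilde v,\ \tilde v-s\tilde v_s,\ \cdot)-f+\kappa^{-1}f\,\tilde v_s+\tilde v_{ss}=0,$$

where $\nabla$ refers to the original variables. This equation satisfies the hypotheses of Savin's theorem uniformly in $P$. For small $\kappa$, it follows that $v$ is bounded in $C^{2,\alpha}$ on a smaller ball. By interpolation, $v$ is small in $C^2$ there.

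Consequently $F_P(\nabla^2v,\nabla v,v,\cdot)-F_P(0,0,0,\cdot)=-f$ is a uniformly elliptic linear equation for $v$, with coefficients bounded in $C^\alpha$. Schauder's estimate gives $\|v\|_{C^{2,\alpha}}\le C\kappa$ on a still smaller fixed ball. This is the assertion. ∎

## 4. Tangential analyticity

**Proposition 5.** *There are a polydisc $\Delta\subset\mathbb C^\nu$ centered at $0$ and $r_1>0$ such that $u$ extends to $\Delta\times(0,r_1)$. The functions $D^iu$, $i\le2$, are continuous there, are holomorphic in $y$, and satisfy $|D^iu|\le Cr$. The extension solves (7).*

*Proof.* Let $E'=rC^\alpha(K)$, with norm $\|r^{-1}f\|_{C^\alpha(K)}$. Let $E$ be the Banach space of $h\in C^2(S)$ that vanish outside $K$ and satisfy

$$\|h\|_E=\sum_{|I|\le2}\|Z_Ih\|_{E'}<\infty.$$

A continuous function vanishing outside $K$ has the same Hölder norm on $K$ as on $S$, because a geodesic leaving $K$ meets $\partial K$. We verify the hypotheses of Lemma 2.

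*The a priori estimate.* Let $L$ be the linearization of (6) at $u$. Take $R$ small. By Lemma 4, on the unit neighborhood of $K$ in $S$, the operator $L$ is uniformly elliptic in the frame $Z$, with real coefficients bounded in $C^\alpha$. Its zeroth-order coefficient is $-(n+1)e^{(n+1)u}/J(\rho)<0$. Moreover,

$$Lr=\big(\tfrac14\mathcal I(1)+O(r)\big)r\le-r\quad\text{on }K,$$

since $\mathcal I(1)=3(1-m)\le-15$.

Let $h\in E$ be real, with $|Lh|\le Mr$. It vanishes on the side and top of $K$, and tends to zero uniformly as $r\to0$. The maximum principle applied to $\pm h-Mr$ gives $|h|\le Mr$. Interior Schauder estimates in the charts $\lambda_P$ then give

$$\|h\|_E\le C\|Lh\|_{E'}.$$

The same estimate follows for complex $h$.

*The family of equations.* Take $\Phi_a$ from Lemma 1 with $k=3$. Choose a smooth function $\chi(r)$ with values in $[0,1]$, equal to $1$ for $r\le R/3$ and to $0$ for $r\ge2R/3$. Set

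$$\Psi_a(y,r)=(\Phi_{\chi(r)a}(y),\ r).$$

This is a $C^3$ diffeomorphism of $S$ that preserves $K$ and is the identity outside $K$. Define $Z_i^a$ by $(Z_if)\circ\Psi_a=Z_i^a(f\circ\Psi_a)$. We claim that on $K$

$$Z_i^a=\sum_lc_{il}(a,y,r)Z_l,\qquad c_{il}(0,y,r)=\delta_{il}, \tag{8}$$

with coefficients holomorphic in $a$ near $0$ and smooth on $\bar B\times[0,R]$.

For $r$ bounded away from $0$, this follows from property 2 of Lemma 1. For $r<R/3$, the field $D$ is unchanged. Since $\Phi_a$ preserves $\mathcal H$, the field $rX_j$ becomes a combination of the $rX_l$. Finally, $r^2T$ becomes a combination of $r^2T$ and the $r\cdot rX_l$. Thus no negative power of $r$ appears, which proves (8).

For small complex $a$, define on $K$

$$G(a,h)=\mathcal F\big(\Psi_a,\ (Z_I^a(u+h))_{|I|\le2}\big).$$

By (8) and Lemma 4, each $Z_I^a(u+h)$ is a holomorphic $E'$-valued function of $(a,h)$. The coefficients in (6), composed with $\Psi_a$, are holomorphic $C^\alpha(K)$-valued functions of $a$. So is $r^{-1}\mathcal F(\Psi_a,0)$. The space $E'$ is a Banach module over $C^\alpha(K)$ and embeds in it. Hence $G$ is holomorphic with values in $E'$, and $\partial_hG(0,0)=L$.

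*The family of solutions.* For real $a$, put $h_a=u\circ\Psi_a-u$, extended by zero outside $K$. This is a $C^3$ function. Composing (6) with $\Psi_a$ gives $G(a,h_a)=0$.

By (8), the maps $\Psi_a$ are uniformly bi-Lipschitz on $S$ for small $a$. By (8) and Lemma 4, the functions $r^{-2}Z_Ih_a$, $|I|\le2$, are then uniformly bounded in $C^\alpha(K)$. So $h_a\in E$, and the region $r\le\eta$ contributes $O(\eta)$ to its norm, uniformly in $a$. On $r\ge\eta/2$ we have $h_a\to0$ in $C^3$. Therefore $h_a\to0$ in $E$.

By Lemma 2, $h_a$ is a convergent power series in $E$. For $r<R/3$,

$$u(\Phi_a(0),r)=u(0,r)+h_a(0,r).$$

Inverting $a\mapsto\Phi_a(0)$ gives the extension and the bounds. Equation (7) extends by the identity theorem. ∎

## 5. Convergence: proof of Theorem A

Shrink $\Delta$ and $r_1$ so that $N$ is holomorphic for $y\in\Delta$ and $|r|<r_1$.

### Step 1. Formal solutions

Let $\ell$ be a variable standing for $\log r$, so that $D=r\partial_r+\partial_\ell$. Consider formal series

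$$P=\sum_{j\ge1}r^jp_j(y,\ell),\qquad\deg_\ell p_j\le j/m, \tag{9}$$

where the $p_j$ are polynomials in $\ell$ with coefficients holomorphic on $\Delta$. This class is closed under products, $D$ and $r\partial_y$. Write $P_k$ for the sum over $j\le k$.

By (7), $N(y,r,\mathbf jP)=\sum_{j\ge1}r^jn_j$ is again of the form (9), and $n_j$ depends only on $p_1,\dots,p_{j-1}$. The formal equation is

$$(j+2+\partial_\ell)(j-m+\partial_\ell)\,p_j=n_j. \tag{10}$$

For $j\ne m$ it has a unique polynomial solution, of the same degree as $n_j$. Since $p_1,\dots,p_{m-1}$ do not involve $\ell$, neither does $n_m$. Hence

$$p_m=\frac{n_m}{m+2}\,\ell+c(y),$$

with $c$ arbitrary. So each holomorphic function $c$ on $\Delta$ determines one formal solution $P^c$. If $n_m=0$, no logarithms occur.

Only even powers of $r$ occur in $P^c$. Indeed, suppose that $P_{j-1}$ has only even powers, so that it is a polynomial in $x$ and $\log x$. By (5), an entry of $H(P_{j-1})$ has only odd powers of $r$ if exactly one of its indices is $n$, and only even powers otherwise. The determinant in (6) therefore has only even powers, and so does $N(y,r,\mathbf jP_{j-1})$. If $j$ is odd, then $n_j=0$ and $j\ne m$, so $p_j=0$.

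### Step 2. Every $P^c$ converges

For $0<\tau\le s$ define

$$\Big\|\sum p_{\beta jk}\,y^\beta r^j\ell^k\Big\|=\sum|p_{\beta jk}|\binom{|\beta|+j}{j}^{-1}s^{|\beta|}\tau^j.$$

This norm is submultiplicative, because $\binom{b+j}{j}\binom{b'+j'}{j'}\le\binom{b+b'+j+j'}{j+j'}$. Let $\|\cdot\|_*$ be the same norm with an extra factor $j^2$.

For a monomial $M=y^\beta r^j\ell^k$ with $k\le j/m$, direct computation gives

$$\|DM\|\le2j\|M\|,\qquad\|r\partial_{y_i}M\|\le(j+1)\frac\tau s\|M\|.$$

Hence, for series of the form (9),

$$\|r^{|\beta|}\partial_y^\beta D^iP\|\le6(\tau/s)^{|\beta|}\|P\|_*\qquad(i+|\beta|\le2).$$

Fix $s$ so that the Taylor series of $c$ and $N$ converge absolutely when all variables have modulus $s$. By (7), each monomial of $N$ contains a factor $r$, or a factor $\zeta_{i\beta}$ with $\beta\ne0$, or two factors $\zeta$. Thus, with $C$ independent of $\tau$,

$$\|N(y,r,\mathbf jP)\|\le C(\tau+\|P\|_*^2)\qquad\text{if }6\|P\|_*\le s.$$

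On polynomials in $\ell$ of degree at most $j/m$, normed by the sum of the moduli of the coefficients, $\partial_\ell$ has norm at most $j/m$. By the Neumann series, the inverse of the operator in (10) has norm at most $C/j^2$ for large $j$. After increasing $C$, this holds for all $j\ne m$. The free term satisfies $\|cr^m\|_*\le C\tau$. Therefore

$$\|P_k^c\|_*\le C_2\big(\tau+\|P_{k-1}^c\|_*^2\big)\qquad\text{if }6\|P^c_{k-1}\|_*\le s.$$

For small $\tau$, induction gives $\|P^c_k\|_*\le2C_2\tau$ for all $k$.

Since $\binom{b+j}{j}\le2^{b+j}$, we obtain $\sum|p_{\beta jk}|(s/2)^{|\beta|}(\tau/2)^j<\infty$. Now $r^j\ell^k=r^{j-mk}(r^m\ell)^k$, and $j-mk$ is even and nonnegative in every term that occurs. So $P^c$ is a convergent power series in

$$y,\qquad x,\qquad x^{n+1}\log x.$$

Its sum $u^c$ may be differentiated term by term, and it solves (7) near the origin.

### Step 3. The solution $u$ is asymptotic to some $P^c$

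In this step, $O(\cdot)$ is locally uniform in $y\in\Delta$. By Cauchy's estimates, such bounds are preserved by $\partial_y$. We show that, for a suitable $c$,

$$D^i(u-P_k^c)=O(r^{k+1/2})\qquad(i\le2,\ k\ge0). \tag{11}$$

The case $k=0$ follows from Proposition 5. For $k<m$ the truncation $P_k^c$ does not involve $c$. We choose $c$ at the step $k=m$.

Assume (11) for $k-1$. Both $\mathbf ju$ and $\mathbf jP_{k-1}$ are $O(r)$, and by (7) we have $\partial N/\partial\zeta_{i0}=O(r)$ on the segment joining them. Their entries with $\beta\ne0$ differ by $O(r^{k+1/2})$. Hence

$$N(y,r,\mathbf ju)=N(y,r,\mathbf jP_{k-1})+O(r^{k+1/2})=\mathcal I(D)P_k+O(r^{k+1/2}).$$

Put $v=u-P_k$, provisionally taking $c=0$ if $k=m$. Then $\mathcal I(D)v=f$, with $f=O(r^{k+1/2})$. A particular solution of this ordinary differential equation is

$$v_0=\frac1{m+2}\Big(r^m\int_{r_*}^rf(y,t)\,t^{-m-1}dt-r^{-2}\int_0^rf(y,t)\,t\,dt\Big),$$

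where $r_*=0$ if $k\ge m$ and $r_*=r_1/2$ otherwise. It satisfies $D^iv_0=O(r^{k+1/2})$ for $i\le2$. We have

$$v-v_0=c_1(y)r^{-2}+c_2(y)r^m,$$

with $c_1,c_2$ holomorphic. Since $v$ is bounded as $r\to0$, we get $c_1=0$. There are three cases for $c_2$.

* If $k<m$, then $c_2r^m=O(r^{k+1/2})$.
* If $k=m$, we choose $c=c_2$.
* If $k>m$, the induction hypothesis gives $v=O(r^{k-1/2})=o(r^m)$, so $c_2=0$.

This proves (11).

### Step 4. The solution $u$ equals $u^c$

Let $h=u-u^c$, and work on $\Delta'\times(0,r_2)$, with $\Delta'$ a small polydisc and $r_2$ small. By Steps 2 and 3, $D^ih=O(r^k)$ uniformly, for $i\le2$ and every $k$.

Subtract the equations (7) for $u$ and $u^c$. The coefficient of $D^2h$ on the right is $O(r)$ and can be absorbed. This gives

$$|D^2h|\le C\sum_{i\le1,\ i+|\beta|\le2}\big|r^{|\beta|}\partial_y^\beta D^ih\big|. \tag{12}$$

Let $\delta(y)$ be the distance to $\partial\Delta'$ in the maximum norm, and put

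$$M_k=\sup\,(\delta/r)^k|D^2h|<\infty.$$

Integration from $r=0$ gives $|D^ih|\le k^{i-2}M_k(r/\delta)^k$ for $k\ge1$ and $i\le2$.

Cauchy's estimate on a disc of radius $\delta/(k+1)$ gives Nagumo's inequality: if $f$ is holomorphic and $|f|\le\delta^{-k}$, then $|\partial_{y_i}f|\le e(k+1)\delta^{-k-1}$. Starting from the bound with index $k-|\beta|$, we obtain for $k\ge3$

$$\big|r^{|\beta|}\partial_y^\beta D^ih\big|\le Ck^{i+|\beta|-2}M_{k-|\beta|}\,(r/\delta)^k.$$

Now (12) yields

$$M_k\le C\big(k^{-1}M_k+M_{k-1}+M_{k-2}\big).$$

For large $k$ the first term is absorbed, and so $M_k\le C_3^{k+1}$ for all $k$. Letting $k\to\infty$ shows that $h=0$ wherever $r<\delta(y)/C_3$.

### Conclusion

We have $u=u^c$ near $p$. Since $u$ is real, the coefficients of its expansion are real for real $y$. This proves the convergence assertion, with $u_{n+1,0}=c$. It also shows that $c$ determines the germ of $w$.

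Conversely, let $c$ be any real analytic germ. Steps 1 and 2 give a solution $u^c$ of (6), which is real because the equation is real. Since $H(u^c)\to0$ as $r\to0$, the function $w=-\log\rho+u^c$ is strictly plurisubharmonic near $p$ and solves (1). This proves the bijection.

Finally, if $u_{n+1,1}=0$ near $p$, then $n_m=0$ and no logarithms occur. In that case $e^{-w}=\rho e^{-u}$ is analytic across $\Gamma$. ∎

## 6. Proof of Theorem B

The hypotheses are invariant under analytic changes of coordinates and of frame. So we may use the fields of §2 and prove analyticity at $0$. Let $B=\{|y|<R\}$ with $R$ small. Unmarked norms are $L^2$ norms. Since $X_1=\partial_1$,

$$\|h\|\le2R\|X_1h\|\qquad(h\in C_c^\infty(B)). \tag{13}$$

*The a priori estimate.* Put $\|h\|_{E_s}=\sum_{|I|\le\mu}\|X_Ih\|_{H^s}$. We claim that, for each integer $s\ge0$,

$$\|h\|_{E_s}\le C_s\|Lh\|_{H^s(B)}\qquad(h\in C_c^\infty(B)). \tag{14}$$

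For $s=0$ this follows from (2) and (13). For the induction step, let $Y$ range over a right-invariant frame of $\mathbb R^\nu$. These fields commute with the $X_j$, so $[L,Y]$ is a smooth combination of the $X_I$ with $|I|\le\mu$. Applying the estimate at level $s-1$ to $h$ and to each $Yh$ gives

$$\|h\|_{E_s}\le C\big(\|Lh\|_{H^s}+\|h\|_{E_{s-1}}\big)\le C'\|Lh\|_{H^s}.$$

*Analyticity.* Fix an integer $s>\nu/2$, so that $H^s(B)$ is a Banach algebra. Let $E'=H^s(B)$, and let $E$ be the completion of $C_c^\infty(B)$ in $\|\cdot\|_{E_s}$, both with complex vector values. Estimate (14) extends to $E$. By dilation and mollification, $E$ contains every $C^{s+\mu}$ function on $\mathbb R^\nu$ that vanishes outside $B$.

Take $\Phi_a$ from Lemma 1 with $k=s+\mu$. Then $h_a=u\circ\Phi_a-u$ lies in $E$ and tends to $0$ in $E$ as $a\to0$. On $\bar B$, the pullback of $X_j$ by $\Phi_a$ is $X_j^a=\sum_lc_{jl}(a,y)X_l$, with $c_{jl}$ holomorphic near $\{0\}\times\bar B$. Set

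$$G(a,h)=F\big(\Phi_a,\ (X_I^a(u+h))_{|I|\le\mu}\big).$$

This map is holomorphic near $(0,0)$ with values in $E'$. To see this, expand $F$ in a Taylor series about $(y,(X_Iu(y)))$. By Cauchy's estimates, the coefficients of order $l$ are bounded by $C^{l+1}$ in $C^s(\bar B)$, so the series converges in the algebra $H^s(B)$.

We have $G(a,h_a)=0$ and $\partial_hG(0,0)=L$. By Lemma 2, $a\mapsto u(\Phi_a(0))$ is analytic near $0$. By property 3 of Lemma 1, so is $u$.

*Condition (3) implies (2).* Let $L_0=\sum A^{jk}X_jX_k$ be the second-order part of $L$, frozen at $0$. Write $Xh$ and $X^2h$ for the families $(X_jh)$ and $(X_jX_kh)$. Integration by parts, together with (3) and $T=[X_1,X_{d+1}]$, gives

$$\|Xf\|^2\le C|(L_0f,f)|,\qquad|(Tf,g)|\le2\|Xf\|\,\|Xg\|.$$

Fourier multipliers in $y_\nu$ commute with the $X_j$. For $h\in C_c^\infty$, take $f=|T|^{1/2}h$ and $g=T|T|^{-1/2}h$. Then

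$$\|Th\|^2\le2\|Xf\|^2\le C\|L_0h\|\,\|Th\|,$$

so $\|Th\|\le C\|L_0h\|$.

Next take $f=X_lh$. The commutator $[L_0,X_l]$ is a constant combination of the $X_jT$. One more integration by parts gives

$$\|X^2h\|^2\le C\big(\|L_0h\|+\|Th\|\big)\|X^2h\|.$$

Thus $\|X^2h\|\le C\|L_0h\|$. By (13), $\|(L-L_0)h\|\le CR\|X^2h\|$ for $h\in C_c^\infty(B)$. For small $R$ this error is absorbed, and (2) follows. ∎
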